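\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Fourier coefficients of cusp forms]{Optimal bounds for Fourier coefficients of cusp forms on hyperbolic manifolds of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be any non-uniform lattice in $SO(d+1,1)$, arithmetic or not, with $d\ge 32$. We prove that the Fourier coefficients of a Maass cusp form for $\Gamma$ are $O(|\xi|^{d/2-1+\eps})$, which saves a full power over Hecke's bound. The exponent does not depend on the spectral gap, and it is attained by known theta lifts whenever $8$ divides $d$.
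\end{abstract}

\maketitle

\section{Introduction and results}

Let $\HH=\{(x,y):x\in\R^d,\ y>0\}$ be hyperbolic space of dimension $d+1$, and $G\cong SO^0(d+1,1)$ its group of orientation preserving isometries. Let $\Gamma$ be a lattice in $G$ with a cusp at $\infty$, and $\Lambda\subset\R^d$ the lattice of translations in $\Gamma$. A Maass cusp form for $\Gamma$ with eigenvalue $d^2/4-r^2$ has an expansion
\begin{equation}\label{expansion}
 \varphi(x,y)=\sum_{0\ne\xi\in\Lambda^*}a(\xi)\,y^{d/2}K_r(2\pi|\xi|y)\,e(\xi\cdot x).
\end{equation}
Since $\varphi$ is bounded, we have Hecke's bound $a(\xi)\ll|\xi|^{d/2}$. It is a classical problem to find the least exponent that can replace $d/2$; see \cite{reznikov} for its statement and history when $d=1$.

For $d=1$ and congruence groups, the Ramanujan conjecture predicts the exponent $0$. A general lattice has no Hecke operators, and at one time it was suspected that Hecke's bound might be the truth there (see \cite{bernstein_reznikov}). The first improvement for Maass forms on general lattices is due to Sarnak \cite{sarnak}, for $d=2$. It was followed by work of Petridis \cite{petridis} and of Bernstein and Reznikov \cite{bernstein_reznikov} for $d=1$. The latter reached the exponent $1/3+\eps$, matching Good's exponent \cite{good} for holomorphic forms. The triple product estimates behind these results were extended to all groups of rank one by Kr\"otz and Stanton \cite{kroetz_stanton}. A dynamical approach of Venkatesh \cite{venkatesh} gives a saving that depends on the spectral gap, and for $d=1$ that dependence was removed in \cite{tanis_vishe,fft}. As far as we know, the best exponent valid for all lattices has not been determined in any dimension.

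In higher dimension that exponent is not $0$. When $8\mid d$, Li, Narita and Pitale \cite{lnp} constructed non-tempered cusp forms whose coefficients have size $|\xi|^{d/2-1}$ along a sequence of frequencies. We show that in large dimension no lattice behaves worse than these examples.

\begin{theorem}[Main result]\label{main}
Let $d\ge32$, let $\Gamma$ be any lattice in $G$ with a cusp at $\infty$, and let $\varphi$ be a Maass cusp form for $\Gamma$. Then the coefficients in \eqref{expansion} satisfy
\[
 a(\xi)\ll_{\varphi,\eps}|\xi|^{d/2-1+\eps}
\]
for every $\eps>0$.
\end{theorem}

Thus the best exponent is exactly $d/2-1$ for $d=32,40,48,\dots$ In Section \ref{sec:optimal} we check this. We also show there that, whatever the dimension, the exponent cannot be lowered for any cusp form with a non-zero period along a totally geodesic hypersurface through the cusp.

Theorem \ref{main} is a consequence of an estimate for expanding horospheres. It needs neither a cusp nor an eigenfunction.

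\begin{theorem}[Twisted horospherical averages]\label{twisted}
Let $d\ge32$, let $\Gamma$ be any lattice in $G$, $g\in G$ and $\psi\in C_c^\infty(\R^d\times\R)$. For every bounded measurable function $f$ on $\Gamma\backslash\HH$ and every $\xi\in\R^d$ with $|\xi|\ge1$ we have
\[
 \iint f\big(g(x,e^u/|\xi|)\big)\,\psi(x,u)\,e(\xi\cdot x)\,dx\,du\ll_{\Gamma,g,\psi,\eps}|\xi|^{-1+\eps}\|f\|_{L^\infty}.
\]
\end{theorem}

Let us describe the proof, writing $T=|\xi|$. We cut $\R^d$ into about $T$ slabs of width $1/T$ orthogonal to $\xi$, and attach to each slab a \emph{bias}, which measures how much $f$ oscillates across it. A closed totally geodesic hypersurface can produce a slab with bias of size $1$, so the most one can hope for is that all the biases add up to $O(T^\eps)$. This is what we prove.

There are two steps. First we allow spheres as well as hyperplanes, so that $\Gamma$ acts. We show that, up to small perturbations, only $O(T^\eps v^{-7})$ of them have bias at least $v$. Then we use that two parallel hyperplanes are tangent at $\infty$. If we magnify a small cell of $\R^d$ and bring it back by an element of $\Gamma$, two biased hyperplanes become two biased spheres, and their point of tangency determines the cell. So very few cells see two well separated biased hyperplanes, and a stopping time argument concludes.

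We borrow several techniques. Ubis \cite{ubis} treated an expanding horosphere in a quotient of $SL_2(\R)^d$ as an oscillating function on $\R^d$. He combined Cauchy's inequality with stationary phase, so that a saving proportional to $d$ outweighs the cost of restricting to a submanifold of small codimension. We use that technique in Section \ref{sec:large}, in the form of a Hal\'asz--Montgomery large values argument \cite{montgomery}. The energy in Section \ref{sec:count} is a Margulis function, of the kind used for geodesic planes by Mohammadi and Oh \cite{mohammadi_oh} and by Lindenstrauss and Mohammadi \cite{lindenstrauss_mohammadi}. We estimate it by counting intersections of pairs, as in C\'ordoba's argument \cite{cordoba}. We need no closing lemma and no spectral gap.

We do not expect the condition $d\ge32$ to be necessary. It comes from two explicit inequalities, in Propositions \ref{large_values} and \ref{rich}. Our results say nothing about the classical case $d=1$.

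We write $e(t)=e^{2\pi it}$. The notations $A\ll B$ and $A=O(B)$ mean $|A|\le CB$ for a constant $C$, and $A\asymp B$ means $A\ll B\ll A$. Constants may depend on $d$, $\Gamma$, $\eps$ and on the parameters called $L$ and $C$ below. In Sections \ref{sec:geometry}--\ref{sec:count} they do not depend on $g$ unless we say so.

\section{Spheres, cusps and cells}\label{sec:geometry}

We use the hyperboloid model in the following form. Let $W$ be the space of real polynomials $w(x)=w_2|x|^2+w_1\cdot x+w_0$ on $\R^d$, and $|w|$ the Euclidean norm of the coefficients. The discriminant $\Delta(w)=|w_1|^2-4w_0w_2$ has signature $(d+1,1)$. Its bilinear form satisfies $\langle w,\mathbf 1\rangle=-2w_2$, where $\mathbf 1$ is the constant polynomial. The group $G$ acts linearly on $W$, preserving $\Delta$, in such a way that
\begin{equation}\label{action}
 (bw)^\sharp(bp)=w^\sharp(p),\qquad\text{where}\quad w^\sharp(x,y)=\frac{w(x)+w_2y^2}{y},
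\end{equation}
for $b\in G$ and $p\in\HH$. Null lines correspond smoothly and equivariantly to points of $\partial\HH$: the line of $|x-\zeta|^2$ corresponds to $\zeta$, and that of $\mathbf1$ to $\infty$.

\begin{definition}[Space of spheres]
For $L\ge d$ let $\Sigma_L=\{\ell\in W:\Delta(\ell)=1,\ |\ell|\le L\}$. The zero set $S_\ell$ of $\ell\in\Sigma_L$ is a sphere or a hyperplane. We put $\dist(\ell,\ell')=\min_\pm|\ell\pm\ell'|$. Balls and separated sets in $\Sigma_L$ refer to this pseudometric.
\end{definition}

We have $|\nabla\ell|^2=1+4\ell_2\ell$. Hence $|\nabla\ell|\asymp1$ near $S_\ell$, and the set $\{|x|\le C:|\ell(x)|\le t\}$ has volume $O(t)$ for all $t>0$.

\begin{lemma}[Contact of two spheres]\label{contact}
For $\ell,\ell'\in\Sigma_L$ and $t>0$, the set $\{x\in S_\ell:|x|\le C,\ |\ell'(x)|\le t\}$ has $(d-1)$-dimensional area $O(t/\dist(\ell,\ell'))$.
\end{lemma}
\begin{proof}
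By compactness we can split $S_\ell\cap\{|x|\le C\}$ into $O(1)$ pieces, each carried to a bounded set by an element of a fixed compact subset of $G$ that sends $\ell$ to the polynomial $x_d$. Areas, distances and the values of $\ell'$ change by bounded factors. So we can assume $\ell=x_d$.

Write $\ell'=q+cx_d$, with $q\in W$ having no linear term in $x_d$. Then $c^2=1-\Delta(q)$, so $\dist(\ell,\ell')\ll|q|$. It remains to see that $|q|\le t$ holds on a subset of measure $O(t/|q|)$ of a fixed ball in $\R^{d-1}$; here $|q|$ in the denominator is the norm of the coefficients. This is clear if the constant term or the linear term of $q$ dominates. Otherwise $|q_2|\gg|q|$, and the condition confines $|x-x_0|^2$ to an interval of length $O(t/|q|)$, for some $x_0=O(1)$. This is enough because $d-1\ge2$.
\end{proof}

Now we fix a lattice $\Gamma$ and a $\Gamma$-invariant family of disjoint open horoballs, based at the parabolic points, whose complement is compact modulo $\Gamma$. The \emph{height} $Y(p)\ge1$ of $p\in\HH$ is the exponential of the distance from $p$ to that complement. We put $o=(0,1)$ and $Y(g)=Y(go)$. The function $\log Y$ is $\Gamma$-invariant and $1$-Lipschitz.

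There are finitely many cusps, and their stabilizers are crystallographic groups of rank $d$. This has two standard consequences. First,
\begin{equation}\label{multiplicity}
 \#\{\gamma\in\Gamma:d_{\HH}(\gamma p,p)\le C\}\ll Y(p)^d .
\end{equation}
Second, for every bounded neighborhood $\mathcal U$ of the identity there is a set $\mathcal H\subset G$ with $G=\Gamma\mathcal H\mathcal U$ that has $O_{\mathcal U}(1)$ elements with height in any dyadic interval. Below, $\mathcal U$ will depend only on $L$.

\begin{definition}[Cells]
For $R\ge1$, a \emph{cell of scale $R$} is a point $x\in R^{-1}\Z^d$ with $|x|\le C$. Let $s_{x,R}\in G$ be the map $(z,y)\mapsto(x+z/R,y/R)$. For $g\in G$ and $\ell\in W$ we put
\[
 g_x=g_{x,R}=gs_{x,R},\qquad \ell_x(z)=(s_{x,R}^{-1}\ell)(z)=R\,\ell(x+z/R).
\]
We choose a decomposition $g_x=\gamma_xh_xb_x$ with $\gamma_x\in\Gamma$, $h_x\in\mathcal H$, $b_x\in\mathcal U$, and we put $\nu_x=b_x\mathbf1$.
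\end{definition}

Note that $Y(h_x)\asymp Y(g_x)\ll RY(g)$, and that $\nu_x$ is a null vector with $|\nu_x|\asymp1$. The next lemma says that $h_x$ and $\nu_x$ almost determine the cell.

\begin{lemma}[Separation of cells]\label{separation}
Fix $h\in\mathcal H$ and a line in $W$. The number of cells of scale $R$ such that $h_x=h$ and $\R\nu_x$ makes an angle $O(1/R)$ with that line is $O(Y(g)^d)$.
\end{lemma}
\begin{proof}
For such a cell, $h^{-1}\gamma_x^{-1}go=b_xs_{x,R}^{-1}o=b_x(-Rx,R)$. This point is at bounded distance from $b_x(0,R)$, which lies at distance $\log R$ from $b_xo$ on the ray towards $b_x\infty$. For two such cells $x,x'$, the rays start at bounded distance from $o$ and their endpoints are at visual distance $O(1/R)$. Hence $d_\HH(\gamma_x^{-1}go,\gamma_{x'}^{-1}go)\ll1$. By \eqref{multiplicity}, $\gamma_x$ takes $O(Y(g)^d)$ values. Each value determines $g(x,1/R)$ up to a bounded distance, so it comes from $O(1)$ cells.
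\end{proof}

\begin{lemma}[Few cells are high in the cusps]\label{cusps}
Let $Y(g)\le R$ and $Z\ge1$. There are $O(R^dZ^{-d/2})$ cells of scale $R$ with $Y(g_x)\ge Z$. For any $\ell\in\Sigma_L$, the number of them with $|\ell(x)|\le C/R$ is $O(R^{d-1}Z^{-(d-1)/2})$.
\end{lemma}
\begin{proof}
Put $k=d$ in the first case and $k=d-1$ in the second. We can assume that $Z$ is large. Move the horoballs by $g^{-1}$. The point $(x,1/R)$ cannot lie in a horoball based at $\infty$, since this would give $Y(g)>R$.

In a horoball with base $\zeta$ and Euclidean diameter $\rho$, the height of $(x,y)$ is $\rho y/(|x-\zeta|^2+y^2)$. So if $(x,1/R)$ has height at least $Z$ there, then
\[
 \rho\ge Z/R,\qquad |x-\zeta|\le(\rho/RZ)^{1/2}.
\]
The last radius lies between $1/R$ and $\rho$. Thus this horoball accounts for $O((\rho R/Z)^{k/2})$ of our cells.

Disjoint horoballs satisfy $|\zeta-\zeta'|^2\ge\rho\rho'$. Hence for $\rho\le1$ only $O(\rho^{-k})$ horoballs with diameter in $[\rho/2,\rho]$ are involved; in the second case their bases lie within $O(\rho)$ of $S_\ell$. Summing over dyadic $\rho\ge Z/R$ gives $O((R/Z)^k)$ cells.

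If $\rho>1$, then $\rho\le Y(g)(1+|\zeta|^2)\ll R+\rho/Z$. So $\rho\ll R$ and $|\zeta|\ll1$. There are $O(1)$ such horoballs, and they give $O(R^kZ^{-k/2})$ cells.
\end{proof}

\section{From characters to hyperplanes}

From now until the end of Section \ref{sec:parallel} we assume $d\ge32$, and $f$ is a measurable function on $\Gamma\backslash\HH$ with $|f|\le1$. No constant depends on $f$.

\begin{definition}[Bias of a sphere]
An \emph{amplitude of class $L$} is a function $\alpha(x,u,\tau)$ on $\R^d\times\R\times\R$ with $\|\alpha\|_{C^{d+1}}\le1$, supported where $|x|\le L$, $|u|\le L$ and $1/L\le|\tau|\le L$. For $T\ge1$ and $\ell\in\Sigma_L$ we put
\[
 k_{\ell,\alpha}(x,u)=T\int_\R\alpha(x,u,\tau)\,e(T\tau\ell(x))\,d\tau .
\]
The \emph{bias} of $\ell$ is
\[
 D_T^L(g,\ell)=\sup_\alpha\Big|\iint f\big(g(x,e^u/T)\big)\,k_{\ell,\alpha}(x,u)\,dx\,du\Big|,
\]
where $\alpha$ runs over the amplitudes of class $L$.
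\end{definition}

Integration by parts gives $k_{\ell,\alpha}\ll T(1+T|\ell(x)|)^{-d-1}$, so for $t\ge0$
\begin{equation}\label{tail}
 \iint_{|\ell(x)|\ge t}|k_{\ell,\alpha}|\,dx\,du\ll(1+Tt)^{-d}.
\end{equation}
In particular $D_T^L\ll1$. The bias is left $\Gamma$-invariant in $g$, even and lower semicontinuous in $\ell$, and increasing in $L$. We shall need two further properties.

\begin{lemma}[Subdivision]\label{subdivision}
There are $C$ and $L'\ge L$, depending only on $L$, such that for $1\le R\le T$ and $\ell\in\Sigma_L$ we have
\[
 D_T^L(g,\ell)\ll R^{1-d}\sum_xD_{T/R}^{L'}(g_x,\ell_x)+(R/T)^d .
\]
The sum runs over the $x\in R^{-1}\Z^d$ with $|x|\le2L$ and $|\ell(x)|\le C/R$, and $\ell_x\in\Sigma_{L'}$ for each of them.
\end{lemma}
\begin{proof}
Take a smooth $\chi\ge0$, supported in $|z|\le d$, whose integer translates add up to $1$. Split $k_{\ell,\alpha}$ with the functions $\chi(R(\cdot-x))$, $x\in R^{-1}\Z^d$. Only $|x|\le2L$ matters. If $C$ is large, the pieces with $|\ell(x)|>C/R$ are supported where $|\ell|\ge1/R$. By \eqref{tail} they contribute $O((R/T)^d)$ in total.

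For the other pieces, $\ell_x(z)=R\ell(x)+\nabla\ell(x)\cdot z+\ell_2|z|^2/R$ has bounded coefficients. We change variables to $z$ and use $T\ell(x+z/R)=(T/R)\ell_x(z)$. We obtain $R^{1-d}$ times an integral of the type that defines $D^{L'}_{T/R}(g_x,\ell_x)$. Its amplitude is $\alpha(x+z/R,u,\tau)\chi(z)$, whose norm is bounded.
\end{proof}

\begin{lemma}[Change of frame]\label{frame}
If $\mathcal U$ is small enough in terms of $L$, then for $h\in G$, $b\in\mathcal U$, $\ell\in\Sigma_L$ and $T\ge1$ we have $b\ell\in\Sigma_{2L}$ and
\[
 D_T^L(hb,\ell)\ll D_T^{2L}(h,b\ell).
\]
\end{lemma}
\begin{proof}
On a fixed bounded region we can write $b(x,y)=(X,yJ)$. Here $X$ and $J$ are smooth functions of $(x,y^2)$, which are $C^{d+2}$-close to $x$ and $1$ respectively. With $y=e^u/T$, make the change of variables
\[
 x'=X,\qquad u'=u+\log J,\qquad\tau'=\tau/J .
\]
It is $C^{d+2}$-close to the identity, uniformly in $T$. Put $\ell'=b\ell$. By \eqref{action},
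\[
 T\tau\ell(x)=T\tau'\ell'(x')+Ty^2\,\tau\,(J\ell'_2-\ell_2).
\]
Since $Ty^2=e^{2u}/T$, the last term has bounded derivatives. We absorb its exponential and the Jacobian into the amplitude. The result is a bounded multiple of an amplitude of class $2L$.
\end{proof}

For a unit vector $\omega\in\R^d$ and $t\in\R$, write $p_t(x)=\omega\cdot x-t$. The next three sections are devoted to the following estimate.

\begin{theorem}[Main result for hyperplanes]\label{main_hyperplanes}
Uniformly in $\omega$ and $T\ge1$ we have
\[
 \int_{\{t:\,p_t\in\Sigma_L\}}D_T^L(g,p_t)\,dt\ll_gT^{-1+\eps}.
\]
\end{theorem}

\begin{proof}[Deduction of Theorems \ref{twisted} and \ref{main}]
Write $\xi=T\omega$. Take $\beta\in C_c^\infty((1/2,2))$ with $\beta(1)=1$, and put $\alpha(x,u,\tau)=\psi(x,u)\beta(\tau)$. Fourier inversion gives
\[
 \psi(x,u)\,e(\xi\cdot x)=\int_\R k_{p_t,\alpha}(x,u)\,e(Tt)\,dt .
\]
For $L$ large in terms of $\psi$, the function $\alpha$ is a fixed multiple of an amplitude of class $L$. Also $|p_t|\ge1$ on the support of $\psi$ whenever $p_t\notin\Sigma_L$, so those $t$ contribute $O(T^{-d})$. Thus Theorem \ref{twisted} follows from Theorem \ref{main_hyperplanes}.

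Now apply Theorem \ref{twisted} to $f=\varphi$ and the frequency $-\xi$, with $g$ the identity. Take $\psi=\psi_1(x)\psi_2(u)$, where the $\Lambda$-translates of $\psi_1$ add up to $1$. The integral equals
\[
 \operatorname{vol}(\R^d/\Lambda)\,a(\xi)\,|\xi|^{-d/2}\int_\R\psi_2(u)\,e^{ud/2}K_r(2\pi e^u)\,du .
\]
Choosing $\psi_2$ so that the last integral is not zero, we get Theorem \ref{main}.
\end{proof}

\section{A large values estimate}\label{sec:large}

In this section we use only that $f$ is bounded. The functions attached to distant spheres are almost orthogonal, with a saving that grows with the dimension.

\begin{lemma}[Almost orthogonality]\label{gram}
For $\ell,\ell'\in\Sigma_L$ and amplitudes $\alpha,\alpha'$ of class $L$ we have
\[
 \iint k_{\ell,\alpha}\,\overline{k_{\ell',\alpha'}}\,dx\,du\ll T\,\big(1+T\dist(\ell,\ell')\big)^{1-d/2}.
\]
\end{lemma}
\begin{proof}
Expand both functions and put $\tau'=\lambda\tau$, so that $L^{-2}\le|\lambda|\le L^2$. We obtain $T^2$ times the integral over $u$ and $\lambda$ of
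\[
 \mathcal I=\iint\beta(x,\tau)\,e(T\tau w(x))\,dx\,d\tau,\qquad w=\ell-\lambda\ell' .
\]
Here $\beta$ has bounded $C^{d+1}$ norm and is supported where $|x|\le L$ and $|\tau|\asymp1$.

We claim that $\mathcal I\ll(1+T|w|)^{-d/2}$. If $|w_0|$ is much larger than $|w_1|+|w_2|$, then $|w(x)|\gg|w|$ on the support, and we integrate by parts in $\tau$. If not, and $|w_1|\ge4L|w_2|$, then the derivative of $w$ in the direction of $w_1$ is $\gg|w|$, and we integrate by parts in that direction. In the remaining case $|w_2|\gg|w|$. By the formula for the Fourier transform of a Gaussian, the integral in $x$ is then $O((T|w_2|)^{-d/2}\|\widehat\beta(\cdot,\tau)\|_{L^1})$, and this norm is bounded. The claim follows.

Since $\Delta(\ell)-\Delta(\lambda\ell')=1-\lambda^2$, we have $||\lambda|-1|\ll|w|$, and then also $\dist(\ell,\ell')\ll|w|$. Integrating $(1+T\dist(\ell,\ell')+T||\lambda|-1|)^{-d/2}$ in $\lambda$ gives the lemma.
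\end{proof}

\begin{proposition}[Large values of the bias]\label{large_values}
There is a constant $C_0=C_0(L)\ge1$ with the following property. Let $0<v\le1$ and $A=C_0v^{-1/7}$. Let $\mathcal S\subset\Sigma_L$ be an $A/T$-separated set on which $D_T^L(g,\cdot)\ge v$. Then every ball of radius $\rho\ge1/T$ contains $O(v^{-2}\rho T)$ elements of $\mathcal S$.
\end{proposition}
\begin{proof}
A ball of radius less than $A/T$ contains $O(1)$ elements. Let $M$ be the supremum of $\#(\mathcal S\cap B)/(\rho T)$ over the balls $B$ of radius $\rho\ge A/T$. It is finite, and we must show that $Mv^2\ll1$.

Take such a ball, with center $\ell_0$ and containing $n\ge1$ elements of $\mathcal S$. For each of them choose an amplitude for which the integral defining the bias is real and at least $v/2$. Let $\Psi$ be the sum of the corresponding $n$ functions $k_{\ell,\alpha}$. Then $\iint|\Psi|\ge nv/2$.

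Outside the set where $|\ell_0(x)|\ll\rho$, which has volume $O(\rho)$, we have $|\ell(x)|\ge\rho$ for all $\ell\in B$. By \eqref{tail} that region contributes $O(nA^{-d})$ to $\iint|\Psi|$. This is less than $nv/4$ if $C_0$ is large. So Cauchy's inequality gives $n^2v^2\ll\rho\iint|\Psi|^2$.

For fixed $\ell\in\mathcal S$, a dyadic decomposition and the hypothesis $d\ge32$ give
\[
 \sum_{\ell'\in\mathcal S,\ \ell'\ne\ell}\big(T\dist(\ell,\ell')\big)^{1-d/2}\ll MA^{2-d/2}\le MA^{-14}=C_0^{-14}Mv^2 .
\]
By Lemma \ref{gram} we get $n^2v^2\ll\rho Tn(1+C_0^{-14}Mv^2)$. Taking the supremum over $B$ gives $Mv^2\ll1+C_0^{-14}Mv^2$, with a constant independent of $C_0$. The result follows for $C_0$ large.
\end{proof}

\section{Counting biased spheres}\label{sec:count}

Proposition \ref{large_values} allows $v^{-2}T$ separated spheres of bias $v$. We now use the invariance under $\Gamma$ to remove the factor $T$.

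\begin{definition}[Energy]
For a finite positive measure $\mu$ on $\Sigma_L$, with mass $|\mu|$, we put
\[
 I_T(\mu)=\iint\frac{d\mu(\ell)\,d\mu(\ell')}{1+T\dist(\ell,\ell')}.
\]
\end{definition}

Let $\mu$ be a probability measure on $\Sigma_L$, let $1\le R\le T^{1/2}$ and $T'=T/R$. Take $C$ and $L'$ from Lemma \ref{subdivision}, and take $\mathcal U$ from Lemma \ref{frame} applied with $L'$. For each cell $x$ of scale $R$ with $|x|\le2L$, restrict $\mu$ to $\{\ell:|\ell(x)|\le C/R\}$, and let $\mu_x$ be the image of that restriction under $\ell\mapsto b_x\ell_x$. For $h\in\mathcal H$ we define a measure on $\Sigma_{2L'}$ by
\[
 \mu^h=R^{1-d}\sum_{x:\,h_x=h}\mu_x .
\]
Lemmas \ref{subdivision} and \ref{frame}, with the invariance under $\Gamma$, give
\begin{equation}\label{recursion}
 \int D_T^L(g,\cdot)\,d\mu\ll\sum_{h\in\mathcal H}\int D_{T'}^{2L'}(h,\cdot)\,d\mu^h+T^{-1}.
\end{equation}
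Only the $h$ with $Y(h)\ll RY(g)$ occur. Each $\ell$ is counted by $O(R^{d-1})$ cells, so $|\mu^h|\ll1$. Moreover, by Lemma \ref{cusps},
\begin{equation}\label{mass}
 |\mu^h|\ll Y(h)^{-(d-1)/2}\qquad\text{if }Y(g)\le R .
\end{equation}
The main point is that $\mu^h$ is not much more concentrated than $\mu$, although we look at it with a coarser resolution.

\begin{lemma}[Non-concentration after subdivision]\label{collision}
Let $A\ge1$, and let $\mathcal B$ be a family of balls of radius $A/T'$ in $\Sigma_{2L'}$ with $A/T'$-separated centers. Then
\[
 \sum_{B\in\mathcal B}\mu^h(B)^2\ll A\,(1+AR/T')\,Y(g)^dI_T(\mu).
\]
\end{lemma}
\begin{proof}
We have $\langle b_x\ell_x,\nu_x\rangle=\langle\ell_x,\mathbf1\rangle=-2\ell_2/R$. So if $B$ has center $\ell_0$ and $\mu_x(B)>0$, then $\langle\ell_0,\nu_x\rangle\ll t$, with $t=1/R+A/T'$. This confines the null line $\R\nu_x$ to an $O(t)$-neighborhood of a sphere of codimension one in $\partial\HH$. That neighborhood is covered by $O(R^dt)$ balls of radius $1/R$. By Lemma \ref{separation}, there are $O(Y(g)^dR^dt)$ such cells with $h_x=h$. Then Cauchy's inequality gives
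\begin{equation}\label{cauchy}
 \sum_B\mu^h(B)^2\ll Y(g)^d(1+AR/T')\,R^{1-d}\sum_x\sum_B\mu_x(B)^2 .
\end{equation}

The balls have bounded overlap, so the double sum is $\ll\iint n(\ell,\ell')\,d\mu\,d\mu$. Here $n(\ell,\ell')$ is the number of cells with $|\ell(x)|\le C/R$ and $\min_\pm|\ell_x\pm\ell'_x|\ll A/T'$.

For such a cell, $\ell_x$ lies in the compact set $\Sigma_{L'}$. So its zero set has area $\gg1$ inside a fixed ball, and there $\ell'_x(z)\ll A/T'$. Scaling back, $S_\ell$ has a piece of area $\gg R^{1-d}$, within $O(1/R)$ of $x$, on which $\ell'$ takes values $O(A/T)$. These pieces have bounded overlap. By Lemma \ref{contact},
\[
 R^{1-d}n(\ell,\ell')\ll\min\Big(1,\frac{A}{T\dist(\ell,\ell')}\Big)\ll\frac{A}{1+T\dist(\ell,\ell')} .
\]
Inserting this in \eqref{cauchy} finishes the proof.
\end{proof}

\begin{proposition}[Small energy implies small bias]\label{energy}
For every $g\in G$, $T\ge1$ and every finite positive measure $\mu$ on $\Sigma_L$ we have
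\[
 \int D_T^L(g,\cdot)\,d\mu\ll T^\eps|\mu|^{3/5}\big(Y(g)^dI_T(\mu)\big)^{1/5}.
\]
\end{proposition}
\begin{proof}
Call $\beta>0$ admissible if the inequality holds with $T^\beta$ in place of $T^\eps$, for every $L$. Since $I_T(\mu)\gg|\mu|^2/T$, the value $1/5$ is admissible. We shall show that if $\beta$ is admissible, then so is every number larger than $31\beta/32$. The proposition follows after finitely many iterations.

By homogeneity we can assume $|\mu|=1$. We can also assume $T\ge2$. Put $J=Y(g)^dI_T(\mu)$, so that $J\gg Y(g)^d/T$. In particular the term $T^{-1}$ in \eqref{recursion} is $O(J^{1/5})$.

Suppose first that $J\le T^{-15/16}$. Take $R=T'=T^{1/2}$. Since $Y(g)^d\ll T$, only $O(\log T)$ elements $h$ occur in \eqref{recursion}. For $0<v\le1$, put $A=C_0(2L')v^{-1/7}$. Cover the set where $D_{T'}^{2L'}(h,\cdot)\ge v$ by the balls of radius $A/T'$ around a maximal $A/T'$-separated subset. By Proposition \ref{large_values} there are $O(v^{-2}T')$ of them. Cauchy's inequality and Lemma \ref{collision} give
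\[
 \mu^h\big\{D_{T'}^{2L'}(h,\cdot)\ge v\big\}\ll(v^{-2}T')^{1/2}(A^2J)^{1/2}\ll v^{-8/7}(T^{1/2}J)^{1/2}.
\]
Both the bias and $|\mu^h|$ are bounded, so integration in $v$ gives
\[
 \int D_{T'}^{2L'}(h,\cdot)\,d\mu^h\ll(T^{1/2}J)^{7/16}\le J^{49/240}\le J^{1/5},
\]
where we used $T^{1/2}\le J^{-8/15}$. So in this case \eqref{recursion} is $O(J^{1/5}\log T)$.

Suppose now that $J>T^{-15/16}$. Take $R=T^{1/32}$. If $Y(g)>R$, then $J\gg T^{d/32-1}\ge1$ and there is nothing to prove. So we can use \eqref{mass}. With $A$ running over the powers of $2$, we have
\[
 I_{T'}(\mu^h)\ll\sum_{A\ge1}A^{-1}(\mu^h\times\mu^h)\{\dist(\ell,\ell')\le A/T'\}.
\]
Each term with $A\le T'/R$ is $O(J)$, by Lemma \ref{collision} applied to a family of balls that covers $\Sigma_{2L'}$. The other terms add up to $O(R/T')=O(T^{-15/16})$. Thus $I_{T'}(\mu^h)\ll J\log T$. Since $\beta$ is admissible, \eqref{mass} gives
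\[
 \int D_{T'}^{2L'}(h,\cdot)\,d\mu^h\ll T^{31\beta/32}\,Y(h)^{\frac d5-\frac{3(d-1)}{10}}(J\log T)^{1/5}.
\]
The exponent of $Y(h)$ is negative, so the sum over $h\in\mathcal H$ converges. By \eqref{recursion} we are done.
\end{proof}

\begin{proposition}[Few spheres are biased]\label{count}
For $0<v\le1$, the set of $\ell\in\Sigma_L$ with $D_T^L(g,\ell)\ge v$ can be covered by $O(T^\eps Y(g)^dv^{-7})$ balls of radius $C_0v^{-1/7}/T$.
\end{proposition}
\begin{proof}
Take a maximal $C_0v^{-1/7}/T$-separated subset, with $N\ge1$ elements, and let $\mu$ be the uniform probability measure on it. Proposition \ref{large_values} and a dyadic decomposition give $I_T(\mu)\ll v^{-2}N^{-1}\log(2T)$. Then Proposition \ref{energy} gives $v^5\ll T^\eps Y(g)^dv^{-2}N^{-1}$.
\end{proof}

\section{Parallel hyperplanes}\label{sec:parallel}

We now fix $g$ and $\omega$, and let the constants depend on $g$. Proposition \ref{count} is strong only when $v$ is large. So we follow each hyperplane $p_t$ into smaller and smaller cells, until its bias exceeds a threshold that decreases with the size of the cell.

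\begin{definition}[Rich hyperplanes]
For a cell $x$ of scale $R$ we put
\[
 v_R(x)=R^{-7/3}\,Y(g_{x,R})^{d/6}.
\]
We say that $t$ is \emph{rich at $x$} if $p_t\in\Sigma_L$ and $D_{T/R}^L(g_{x,R},p_t)>v_R(x)$. We write $E_R^L(x)$ for the set of such $t$, and $|E_R^L(x)|$ for its Lebesgue measure.
\end{definition}

By Lemma \ref{cusps}, for $R\ge Y(g)$ we have
\begin{equation}\label{mean_threshold}
 R^{-d}\sum_xv_R(x)\ll R^{-7/3}.
\end{equation}

\begin{proposition}[Rich hyperplanes are rare]\label{rich}
For $Y(g)\le R\le T^{1/2}$ we have
\[
 R^{-d}\sum_xv_R(x)\,|E_R^L(x)|\ll T^{-1+\eps},
\]
where $x$ runs over the cells of scale $R$.
\end{proposition}
\begin{proof}
Take $\mathcal U$ from Lemma \ref{frame}. For $h\in\mathcal H$ put $v^h=R^{-7/3}Y(h)^{d/6}$. If $h_x=h$ and $t$ is rich at $x$, then
\[
 D_{T/R}^{2L}(h,b_xp_t)\gg v_R(x)\asymp v^h .
\]
In particular only the $h$ with $v^h\ll1$ matter. Note that $(v^h)^{-1/7}\le R^{1/3}$. By Proposition \ref{count}, all these vectors $b_xp_t$ lie in a family $\mathcal B_h$ of Euclidean balls of $W$ of radius $\delta$, where
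\[
 \delta\asymp R^{4/3}/T,\qquad\#\mathcal B_h\ll T^{\eps/2}Y(h)^d(v^h)^{-7}=T^{\eps/2}R^{49/3}Y(h)^{-d/6}.
\]

Call $x$ \emph{narrow} if $E_R^L(x)$ has diameter at most $2\delta R$, and \emph{wide} otherwise. A narrow cell has $|E_R^L(x)|\ll R^{7/3}/T$. By \eqref{mean_threshold}, the narrow cells contribute $O(1/T)$.

Let $x$ be a wide cell with $h_x=h$, and let $B\in\mathcal B_h$ contain $b_xp_t$ for some rich $t$. There is another rich $t'$ with $|t-t'|\ge\delta R$, and $b_xp_{t'}$ lies in some $B'\in\mathcal B_h$. Now
\[
 b_xp_t-b_xp_{t'}=(t'-t)\,\nu_x ,
\]
and this vector is within $2\delta$ of the difference of the centers of $B$ and $B'$. Hence $B$ and $B'$ determine the line $\R\nu_x$ up to an angle $O(1/R)$. By Lemma \ref{separation} they determine $x$ up to $O(1)$ possibilities. So there are $O((\#\mathcal B_h)^2)$ such pairs $(x,B)$.

For each pair, the set of $t$ with $b_xp_t\in B$ has measure $O(\delta)$. Therefore the wide cells contribute
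\[
 \ll R^{-d}\,\delta\sum_hv^h(\#\mathcal B_h)^2\ll T^{-1+\eps}R^{95/3-d}\sum_hY(h)^{-d/6}.
\]
The last sum converges, and $95/3<32\le d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_hyperplanes}]
Fix an integer $m\ge d/\eps$. Put $Q=\lceil T^{3/(7m)}\rceil$ and $R_j=Q^j$ for $0\le j\le m$. We can assume that $T$ is so large that $Q\ge Y(g)$ and $T^{3/7}\le R_m\le T^{1/2}$.

Let $L_0=L$, and let $L_{j+1}$ be the constant $L'$ that Lemma \ref{subdivision} attaches to $L_j$. Let $X_0=\{0\}$. The \emph{children} of $x\in X_j$ are the points $x+z/R_j$ with $z\in Q^{-1}\Z^d$ and $|z|\le2L_j$. Let $X_{j+1}$ be the set of all of them. Then $X_j$ is a bounded subset of $R_j^{-1}\Z^d$, and each point of $X_{j+1}$ is a child of $O(1)$ points of $X_j$.

For $x\in X_j$ put
\[
 F_j(x,t)=D_{T/R_j}^{L_j}(g_{x,R_j},p_t)
\]
if $p_t\in\Sigma_{L_j}$, and $F_j(x,t)=0$ otherwise. We have $s_{x,R_j}s_{z,Q}=s_{x+z/R_j,R_{j+1}}$ and $s_{z,Q}^{-1}p_t=p_{Q(t-\omega\cdot z)}$. So Lemma \ref{subdivision} gives
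\begin{equation}\label{tree}
 F_j(x,t)\ll Q^{1-d}\sum_zF_{j+1}\big(x+z/R_j,\,Q(t-\omega\cdot z)\big)+T^{-1}.
\end{equation}

Write $v_j=v_{R_j}$. Put $E_j(x)=E_{R_j}^{L_j}(x)$ for $j\ge1$, and $E_0(0)=\emptyset$. Since $v_0\ge1$, for every $j\ge0$ we have
\begin{equation}\label{poor}
 F_j(x,t)\ll v_j(x)\qquad\text{for }t\notin E_j(x).
\end{equation}
Define
\[
 U_j=R_j^{-d}\sum_{x\in X_j}\int_{t\notin E_j(x)}F_j(x,t)\,dt .
\]
All these integrals are over bounded sets, and $U_0$ is the integral in the theorem. By \eqref{poor} and \eqref{mean_threshold} we have $U_m\ll R_m^{-7/3}\le T^{-1}$.

For $j<m$ we split the pairs $(x,t)$ in $U_j$ into two classes. In the first class, $Q(t-\omega\cdot z)\notin E_{j+1}(x+z/R_j)$ for every child of $x$. For these pairs we use \eqref{tree}. The change of variable $t\mapsto Q(t-\omega\cdot z)$ supplies a factor $Q^{-1}$, so they contribute $O(U_{j+1}+T^{-1})$.

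For the remaining pairs we use \eqref{poor}. For fixed $x$, they form a set of measure at most $Q^{-1}\sum_{x'}|E_{j+1}(x')|$, where $x'$ runs over the children of $x$. The points $(x,1/R_j)$ and $(x',1/R_{j+1})$ are at hyperbolic distance $\log Q+O(1)$, so $v_j(x)\ll Q^{7/3+d/6}v_{j+1}(x')$. Thus these pairs contribute
\[
 \ll Q^{d-1}Q^{7/3+d/6}\,R_{j+1}^{-d}\sum_{x'\in X_{j+1}}v_{j+1}(x')\,|E_{j+1}(x')|\ll Q^{2d}\,T^{-1+\eps},
\]
by Proposition \ref{rich}.

We have shown that $U_j\ll U_{j+1}+Q^{2d}T^{-1+\eps}$. Since $m$ is fixed and $Q^{2d}\ll T^\eps$, we conclude that $U_0\ll T^{-1+2\eps}$. As $\eps$ is arbitrary, this proves Theorem \ref{main_hyperplanes}, and with it Theorems \ref{twisted} and \ref{main}.
\end{proof}

\section{Optimality of the exponent}\label{sec:optimal}

We first read off the size of the coefficients of the forms in \cite{lnp}.

\begin{proposition}[Theta lifts attain the bound]
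If $8\mid d$, there are a lattice $\Gamma$ in $G$ and a Maass cusp form for $\Gamma$ with $|a(\xi)|\gg|\xi|^{d/2-1}$ for infinitely many $\xi$.
\end{proposition}
\begin{proof}
Theorem 1.1 of \cite{lnp} says the following. Take an even unimodular lattice of rank $d$, and let $q$ be half the squared length on it. Take a Maass cusp form for $SL_2(\Z)$, with coefficients $c(n)$ relative to the Whittaker functions; in this normalization Hecke's bound is $c(n)\ll1$. Then the numbers
\[
 \mathcal A(\lambda)=q(\lambda)^{1/2}\sum_{k\mid\lambda}c\big(-q(\lambda)/k^2\big)\,k^{d/2-2},
\]
with $\lambda\neq0$ in that lattice, are the Fourier coefficients of a cusp form for an arithmetic lattice in $O(1,d+1)$. After a linear change of coordinates they are a constant multiple of the $a(\xi)$ in \eqref{expansion}, with $|\xi|$ proportional to $q(\lambda)^{1/2}$.

Choose the lattice $E_8^{d/8}$ and a root $\lambda_0$ in it. Choose an even or odd Hecke eigenform, so that $c(-1)\ne0$. For every prime $p$ we get $\mathcal A(p\lambda_0)=c(-1)p^{d/2-1}+O(p)$.
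\end{proof}

The next result holds for arbitrary lattices and shows that totally geodesic hypersurfaces force coefficients of this size.

\begin{proposition}[Periods force large coefficients]
Let $d\ge2$ and let $\varphi$ be as in \eqref{expansion}. Suppose that the hyperplane $P=\{x_1=0\}\subset\HH$ has finite volume modulo its stabilizer $\Gamma_P$, and that $\int_{\Gamma_P\backslash P}\varphi\ne0$. Then $a(\xi)$ is not $o(|\xi|^{d/2-1})$.
\end{proposition}
\begin{proof}
The horoball at $\infty$ meets $P$ in a horoball of $P$. Its quotient by the stabilizer of $\infty$ in $\Gamma_P$ embeds in $\Gamma_P\backslash P$, so it has finite volume. Hence $\infty$ is a cusp of $\Gamma_P$, and $\Lambda'=\Lambda\cap\{x_1=0\}$ has rank $d-1$.

The mean of $\varphi(0,x',y)$ over $x'\in\R^{d-1}/\Lambda'$ is
\[
 y\sum_\xi\frac{a(\xi)}{|\xi|^{d/2-1}}\,(|\xi|y)^{d/2-1}K_r(2\pi|\xi|y),
\]
where $\xi$ runs over the non-zero elements of the rank one lattice $\Lambda^*\cap\R(1,0,\dots,0)$. Expanding closed horospheres equidistribute in a hyperbolic quotient of finite volume (see for instance \cite{sodergren}). So as $y\to0$ this mean tends to the mean of $\varphi$ on $\Gamma_P\backslash P$, which is not zero.

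On the other hand $|\operatorname{Re}r|<d/2$, so $s^{d/2-1}K_r(2\pi s)\ll s^{\eta-1}e^{-s}$ for some $0<\eta<1$. If $a(\xi)=o(|\xi|^{d/2-1})$, comparison with an integral shows that the mean tends to zero. This is a contradiction.
\end{proof}

\end{document}
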